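# Directed Multicut with three terminal pairs in time $2^{O(k\log k)}n^{O(1)}$ via faster flow-augmentation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic $2^{O(k\log k)}n^{O(1)}$-time algorithm for Directed Multicut with three terminal pairs. The task is to delete at most $k$ non-terminal vertices of an $n$-vertex directed graph so that no $s_it_i$-path remains for $i=1,2,3$. Hatzel, Jaffke, Lima, Masařík, Pilipczuk, Sharma, and Sorge (SODA 2023) proved this problem fixed-parameter tractable, by a randomized algorithm with no explicit dependence on $k$. Our bound equals the best one known for two pairs. Under the Exponential Time Hypothesis it is optimal up to the factor $\log k$ in the exponent.

There are two main ingredients. The first is a new proof of directed flow-augmentation, which raises the success probability from $2^{-O(k^4\log k)}$ to $2^{-O(k\log k)}$. The second is an irrelevant-vertex rule with a threshold polynomial in $k$ and $\log n$. It allows a direct dynamic program to take the place of first-order model checking.

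## 1 Introduction

Graph separation problems ask for a small set of vertices or arcs that destroys a prescribed family of paths. Once such a problem is known to be solvable in time $f(k)n^{O(1)}$, where $k$ is the size of the cutset, the next goal is to determine the best function $f$.

In Directed Multicut the paths to be destroyed are those from $s_i$ to $t_i$, for given terminal pairs $(s_i,t_i)$. One pair is the minimum cut problem. Chitnis, Hajiaghayi, and Marx [5] proved fixed-parameter tractability for two pairs, as a consequence of their algorithm for Directed Multiway Cut. The dependence on $k$ was improved to $2^{O(k^2)}$ in [4], and recently to $2^{O(k\log k)}$ by Chu, Liu, Lokshtanov, Peng, Tian, and Xiao [6]. Pilipczuk and Wahlström [16] showed that four pairs are W[1]-hard.

Hatzel et al. [9] settled the remaining case of three pairs with a randomized fixed-parameter algorithm. Their proof uses a Ramsey argument and first-order model checking on structures of bounded twin-width, and it gives no explicit $f$. To our knowledge, no explicit bound has appeared since. We prove the following.

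**Theorem 1.1.** *Directed Multicut with three terminal pairs can be solved by a deterministic algorithm in time $2^{O(k\log k)}n^{O(1)}$.*

The main point is the running time. The randomness in [9] comes only from flow-augmentation, whose basic form was derandomized in the journal version of [11].

We keep the plan of [9]. Shadow removal lets us look for a solution after whose deletion every non-terminal is reached from a source and reaches a sink. Flow-augmentation turns the three separators inside this solution into minimum cuts. The choice of these cuts is then a constraint satisfaction problem (CSP) with at most $3k$ variables, each ranging over the vertices of a flow path. A vertex shared by two separators gives an equality constraint between two differently ordered copies of one set.

The first obstacle to Theorem 1.1 is the cost of flow-augmentation. The theorem of Kim, Kratsch, Pilipczuk, and Wahlström [11] has success probability $2^{-O(k^4\log k)}$, and this is still the bound quoted in recent work [1]. We improve it to the bound known for undirected graphs [12]. Below, $N+A$ is the network $N$ with the arcs of $A$ added with infinite capacity.

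**Theorem 1.2.** *There is a randomized polynomial-time algorithm that, given a directed network $N$ with vertices $s,t$ and an integer $k$, samples a set of arcs $A$ with the following property. Every inclusion-wise minimal $st$-cut with at most $k$ arcs is a minimum $st$-cut of $N+A$ with probability at least $2^{-O(k\log k)}$.*

We prove this in the stronger form for star cuts used in [11], together with a deterministic version (Theorem 2.3). It can therefore replace the original theorem in applications. For instance, a minimum-weight $st$-cut with at most $k$ arcs can now be found in time $2^{O(k\log k)}n^{O(1)}$, by computing a minimum-weight minimum cut in each augmented network.

The proof does not use the recursion of [11]. We maintain lists of vertices that begin on the source side of the unknown cut, and lists that end on its sink side. If a list of the first kind reaches one of the second kind in the residual graph, we can safely increase the flow. Otherwise we are done, or we can build a list that captures an endpoint of one more cut arc. There are at most $3k$ such steps, and each succeeds with probability $k^{-O(1)}$.

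The second obstacle is the complexity of the equality constraints. Hatzel et al. showed that a large grid minor in such a constraint contains an irrelevant vertex. They derive an $s_3t_3$-path from pairs of walks with common endpoints, called *soybeans*, which they extract from the internals of flow-augmentation. We aim for the same contradiction, but we find the necessary walks in the residual graph of the final flow. Direct counting then shows that average density $O(k^2\log^2 n)$ already yields an irrelevant vertex.

The resulting sparse CSP can be solved by two known ideas: the greedy merging of intervals of Guillemot and Marx [8], and the dynamic programming over red-connected sets of Bonnet, Geniet, Kim, Thomassé, and Watrigant [2]. For a general study of CSPs with few variables, see [10]. For shadow removal we use the method of Chu et al. [6].

Theorem 1.1 is close to optimal. Consider a graph with a proper 3-colouring. Orient each edge both ways, add arcs from $s_i$ to the vertices of colour $i$, and add arcs from the vertices of the other two colours to $t_i$. The multicuts are exactly the vertex covers. Subdividing every edge twice makes any graph 3-colourable and raises its vertex cover number by the number of edges. Hence the Exponential Time Hypothesis excludes time $2^{o(k)}n^{O(1)}$ (see [7, Chapter 14]). We have not been able to close the remaining gap. As far as we know, a $2^{O(k)}n^{O(1)}$ algorithm is open even for two pairs.

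**Organization.** Section 2 states the shadow removal and flow-augmentation theorems. Section 3 solves the CSP. Section 4 proves Theorem 1.1, assuming the irrelevant-vertex rule, which is established in Section 5. Sections 6 and 7 prove the two theorems stated in Section 2.

## 2 Preliminaries

We assume $k,n\ge2$, and logarithms are binary. A vertex *reaches* another if there is a directed path from the first to the second. We write $\delta^+(X)$ for the set of arcs leaving $X$, and $P[u,v]$ for a subpath of $P$.

An instance consists of a directed graph $G$, *sources* $s_1,s_2,s_3$, *sinks* $t_1,t_2,t_3$, and an integer $k$. A *solution* is a set of at most $k$ non-terminals that meets every $s_it_i$-path for $i=1,2,3$.

To *bypass* a set $B$ of non-terminals, add an arc $uv$ whenever $u,v\notin B$ are joined by a $uv$-path with all internal vertices in $B$, and then delete $B$. Call the result $G/B$. If $S\cap B=\emptyset$, then reachability between vertices outside $B\cup S$ is the same in $G-S$ and in $(G/B)-S$. So the solutions of $G/B$ are the solutions of $G$ that avoid $B$.

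The input may declare some vertices undeletable, as in [9]; this also covers arc deletion. We attach a new source to each $s_i$ and a new sink to each $t_i$, and bypass the old terminals and the undeletable vertices. Thus we may assume that the six terminals are distinct, that sources have no incoming arcs, that sinks have no outgoing arcs, and that all non-terminals are deletable.

We will use the estimate
$$(k\log n)^{O(k)}\le 2^{O(k\log k)}n^{O(1)}. \tag{1}$$
It is clear if $\log n\le k^2$. Otherwise the left side is $2^{O(\sqrt{\log n}\,\log\log n)}$.

All derandomization rests on the following standard fact.

**Lemma 2.1.** *Given at most $r$ nonzero integers of absolute value at most $n$, some prime $p=O((r\log n)^2)$ divides none of them.*

*Proof.* Their product has at most $r\log n$ prime divisors, and the $j$-th prime is $O(j^2)$. ∎

**Shadows.** The *reverse shadow* of $S$ consists of the non-terminals of $G-S$ that reach no sink in $G-S$. The *forward shadow* consists of those reached from no source. We call $S$ *shadowless* if both are empty.

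**Theorem 2.2.** *In time $(k\log n)^{O(k)}n^{O(1)}$ one can list $(k\log n)^{O(k)}$ sets of non-terminals such that, if $G$ has a solution, then $G/B$ has a shadowless solution for some listed set $B$.*

### 2.1 Ordered CSP

An *ordered CSP* has variables $x_1,\dots,x_m$ with linearly ordered domains $D_1,\dots,D_m$ of size at most $n$. There are two kinds of constraints, each on two distinct variables.

- A *monotone constraint* on $(x_i,x_j)$ forbids a subset of $D_i\times D_j$. If $(u,v)$ is forbidden, then so is every $(u',v')$ with $u'\ge u$ and $v'\le v$. Each ordered pair of variables has at most one such constraint.
- An *equality constraint* $x_i=x_j$ joins variables whose domains are the same set, possibly with different orders. Each variable is in at most two such constraints.

A *division* of an equality constraint is a partition of $D_i$ into $\alpha$ intervals together with a partition of $D_j$ into $\beta$ intervals. Its *cells* are the intersections of an interval of the first partition with an interval of the second. The division is *$\Delta$-dense* if more than $\Delta(\alpha+\beta)$ cells are nonempty.

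### 2.2 Flow-augmentation

A *network* is a directed graph with distinguished vertices $s\ne t$ whose arcs have capacity $1$ or $\infty$. A *cut* is a set of unit arcs meeting every $st$-path. A *flow* $\mathcal P$ is a collection of $st$-paths that share no unit arc.

The *residual graph* $R$ of $\mathcal P$ contains all arcs except the unit arcs used by $\mathcal P$, and also the reversal of every arc used by $\mathcal P$. The flow is maximum if and only if $s$ does not reach $t$ in $R$. A vertex set is *closed* if no arc of $R$ leaves it. We need two facts.

- **(F1)** A vertex on a flow path reaches all earlier vertices of that path in $R$. Consequently, if $Y$ is closed, $s\in Y$, and $t\notin Y$, then $Y$ meets every flow path in a prefix, and $\delta^+(Y)$ consists of exactly one unit arc from each flow path.
- **(F2)** Suppose $s\in X$, $t\notin X$, and $\delta^+(X)$ consists of $z$ unit arcs. Then at most $z-|\mathcal P|$ arcs of $R$ leave $X$. Indeed, if the flow paths enter $X$ a total of $a$ times, they use $|\mathcal P|+a$ arcs of $\delta^+(X)$.

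For a cut $Z$ of a network $N$, its *source side* $X$ is the set of vertices reached from $s$ in $N-Z$. Following [11], $Z$ is a *star cut* if $Z=\delta^+(X)$. Every minimal cut is a star cut.

Let $\mathcal P$ be a flow in $N+A$. The pair $(A,\mathcal P)$ is *compatible* with a star cut $Z$ if:

1. no arc of $A$ leaves $X$;
2. every path of $\mathcal P$ contains exactly one arc of $Z$; and
3. these $|\mathcal P|$ arcs form a cut of $N+A$.

The arcs in item 3 then form a minimum cut. In the language of [11], they are the core of $Z$, and $\mathcal P$ is a witnessing flow. If $Z$ is minimal, they are all of $Z$. Thus the next theorem implies Theorem 1.2.

**Theorem 2.3.** *There is a randomized polynomial-time algorithm that, given an $n$-vertex network $N$ and an integer $k$, either fails or returns an arc set $A$ and a maximum flow $\mathcal P$ of $N+A$ with $|\mathcal P|\le k$. For every star cut $Z$ with $|Z|\le k$, it returns a pair compatible with $Z$ with probability at least $2^{-O(k\log k)}$.*

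*Moreover, one can deterministically list $(k\log n)^{O(k)}$ such pairs, in time $(k\log n)^{O(k)}|N|^{O(1)}$, so that every star cut of size at most $k$ is compatible with a listed pair.*

## 3 Ordered CSP with sparse equality constraints

**Theorem 3.1.** *Given an ordered CSP and $\Delta\ge1$, in time $(m+\Delta)^{O(m)}n^{O(1)}$ one can find a satisfying assignment, determine that none exists, or find a $\Delta$-dense division of an equality constraint.*

*Proof.* We may assume that all domains are nonempty. We maintain a partition of every domain into intervals, called *parts*. Initially all parts are singletons. Two parts $I\subseteq D_i$ and $J\subseteq D_j$ are *red neighbours* if some constraint between $x_i$ and $x_j$ is satisfied by some, but not all, pairs in $I\times J$. We first merge parts while keeping the red degree low, and then run a dynamic program along the merges.

**Links.** The *links* of an equality constraint are its satisfying pairs. For a monotone constraint, identify both domains with intervals of integers. Its *links* are the forbidden pairs $(u,v)$ for which $(u-1,v+1)$ is not a forbidden pair. Two parts are *linked* if some constraint has a link between them. The *degree* of a part is the number of parts linked to it.

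Red neighbours are linked. This is clear for an equality constraint. For a monotone constraint that is not constant on $I\times J$, take a forbidden pair $(u,v)\in I\times J$ maximizing $v-u$. It is not $(\min I,\max J)$, since otherwise all of $I\times J$ would be forbidden. Hence one of $(u-1,v)$ and $(u,v+1)$ lies in $I\times J$, and that pair is allowed. By monotonicity $(u-1,v+1)$ is not forbidden, so $(u,v)$ is a link.

A monotone constraint has no two links $(u,v)$ and $(u',v')$ with $u'<u$ and $v'>v$. Number the parts of each domain in order. Then distinct pairs of parts linked by this constraint have distinct index sums. So if the two domains have $\alpha$ and $\beta$ parts, the constraint links at most $\alpha+\beta$ pairs.

**Merging.** Put $d=16(m+\Delta)$. We maintain that every non-singleton part has degree at most $d$.

If the current parts give a $\Delta$-dense division of an equality constraint, we return it. Otherwise, let $\nu$ be the total number of parts. Each variable is in at most $2m$ monotone constraints and two equality constraints. So there are at most $2(m+\Delta)\nu$ linked pairs, and the degrees sum to at most $4(m+\Delta)\nu$.

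If $\nu\ge2m$, there are at least $(\nu-m)/2\ge\nu/4$ disjoint pairs of consecutive parts, and one of them has degree sum at most $d$. If $\nu<2m$, every pair of consecutive parts has degree sum at most $4m\le d$. We merge such a pair. The new part has degree at most $d$, and no other degree increases. After at most $mn$ merges, each domain is a single part.

A singleton has at most one red neighbour per constraint, and so at most $2m+2\le d$ in total. Hence the red graph has maximum degree at most $d$ at every stage.

**Dynamic programming.** A *box* is a set of parts containing at most one part of each domain. It is *feasible* if one can pick a value in each of its parts so that all constraints among the corresponding variables hold. It is *connected* if it induces a connected red graph. A connected box is the vertex set of a red walk with at most $2m-2$ steps. So at each stage there are at most $mn\,d^{2m}$ connected boxes, and we can enumerate them.

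At each stage we store which connected boxes are feasible, together with witnesses. This table determines the feasibility of *every* box at that stage. Indeed, constraints between parts in different red components of a box are constant on those parts. The box is feasible exactly when all these constraints hold and each component is feasible.

Initially, the connected boxes are single parts, and all are feasible. Now suppose $I$ and $I'$ have just been merged. A box not using $I\cup I'$ is a box of the previous stage. A box using $I\cup I'$ is feasible exactly when replacing this part by $I$ or by $I'$ gives a feasible box of the previous stage. Thus each table can be computed from the preceding one. The last table decides the box consisting of all domains. ∎

## 4 The algorithm for three terminal pairs

We describe the steps in the order in which they are performed.

**Shadow removal.** Apply Theorem 2.2 and process each graph $G/B$ separately, renaming it $G$. It now suffices to find some solution whenever a shadowless one exists.

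**Flow-augmentation and reduction to ordered CSP.** Build a network $N$ as follows. Replace each non-terminal $v$ by a unit arc $\bar v=v^-v^+$. For a terminal $v$, put $v^-=v^+=v$. Replace each arc $uv$ of $G$ by an infinite-capacity arc $u^+v^-$. A set of non-terminals separates $s_i$ from $t_i$ exactly when its unit arcs form an $s_it_i$-cut of $N$.

Apply the deterministic version of Theorem 2.3 to $(N,s_i,t_i)$ for each $i$. A *branch* consists of:

- one listed pair $(A_i,\mathcal P_i)$ for each $i$; and
- a partition of the disjoint union of $\mathcal P_1,\mathcal P_2,\mathcal P_3$ into at most $k$ *classes*, each containing at most one path from each flow.

There are at most $k^{3k}$ such partitions, and so $(k\log n)^{O(k)}$ branches. Fix one, and let $R_i$ be the residual graph of $\mathcal P_i$ in $N+A_i$.

For a non-terminal $u$, let $Y_i(u)$ be the set of vertices reached from $u^-$ in $R_i$. Let $Y_i'(u)$ be the set of vertices that reach $u^+$ in $R_i$. We call $u$ a *candidate* for $P\in\mathcal P_i$ if $\bar u$ lies on $P$ and:

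- **(C1)** $N$ has a path from $u^+$ to $t_i$ that avoids $Y_i(u)$;
- **(C2)** $N$ has a path from $s_i$ to $u^-$ that avoids $Y_i'(u)$.

These paths lie in $N$, so they use no added arcs. Condition (C1) implies $u^+,t_i\notin Y_i(u)$.

Create a variable $x_P$ for each flow path $P$. Its domain consists of the vertices that are candidates for every path in the class of $P$, in the order $<_P$ of their appearance on $P$. Add the following constraints.

- For distinct $P,Q\in\mathcal P_i$, forbid $(x_P,x_Q)=(u,v)$ whenever $v^+\in Y_i(u)$. By (F1), this constraint is monotone.
- For distinct $P,Q$ in the same class, require $x_P=x_Q$.

This is an ordered CSP with at most $3k$ variables.

**Lemma 4.1.** *In every branch, the set of values of a satisfying assignment is a solution.*

*Proof.* Let $u_P$ be the value of $x_P$. There are at most $k$ distinct values. Fix $i$. If $\mathcal P_i$ is empty, there is no $s_it_i$-path, because the flow is maximum. Otherwise, put $Y=\bigcup_{P\in\mathcal P_i}Y_i(u_P)$. This set is closed in $R_i$ and contains $s_i$. For $P\in\mathcal P_i$ it contains $u_P^-$. By (C1) and the monotone constraints, it contains neither $t_i$ nor $u_P^+$. By (F1), the cut $\delta^+(Y)$ consists precisely of the arcs $\bar u_P$ with $P\in\mathcal P_i$. ∎

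For the converse, fix a shadowless solution $S$ and minimal $s_it_i$-separators $S_i\subseteq S$. Let $Z_i=\{\bar v:v\in S_i\}$, and let $X_i$ be the source side of this minimal cut.

If $(A_i,\mathcal P_i)$ is compatible with $Z_i$, then each $P\in\mathcal P_i$ contains exactly one arc $\bar v_P$ of $Z_i$. Call a branch *correct* if all three pairs are compatible and two paths $P,Q$ share a class exactly when $v_P=v_Q$. By Theorem 2.3, a correct branch exists.

**Lemma 4.2.** *In a correct branch, $x_P=v_P$ is a satisfying assignment. Moreover, let $P\in\mathcal P_i$, and let $u\notin S$ be a candidate for $P$.*

1. *If $u<_Pv_P$, then $u$ does not reach $t_i$ in $G-S$.*
2. *If $u>_Pv_P$, then $s_i$ does not reach $u$ in $G-S$.*

*Proof.* Since $|Z_i|=|\mathcal P_i|$, fact (F2) shows that $X_i$ is closed in $R_i$. Hence, for $P\in\mathcal P_i$, we have $Y_i(v_P)\subseteq X_i$ and $Y_i'(v_P)\cap X_i=\emptyset$.

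By minimality, $N$ has an $s_it_i$-path whose only arc in $Z_i$ is $\bar v_P$. Its part before this arc lies in $X_i$, and its part after this arc lies outside $X_i$. This proves (C1) and (C2) for $v_P$. The monotone constraints hold because $v_Q^+\notin X_i$ for all $Q\in\mathcal P_i$. The equality constraints hold by the definition of a correct branch.

The path $P$ also lies in $X_i$ before $\bar v_P$ and outside $X_i$ after it. So $u^+\in X_i$ in case 1, and $u^-\notin X_i$ in case 2. Both claims follow, since $Z_i=\delta^+(X_i)$ and $S_i\subseteq S$. ∎

**Removing irrelevant vertices.** Set
$$\Delta=7k^2(1+\log n)^2.$$
We will delete values from the domains, always deleting a value from all domains of a class at once. The next lemma applies at every point of this process and is proved in Section 5.

**Lemma 4.3.** *Given a $\Delta$-dense division of a constraint $x_P=x_Q$, one can find in polynomial time a value $v$ in the current domain of $x_P$ such that, if the branch is correct, then $v\ne v_P$.*

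*Proof of Theorem 1.1.* In each branch, run the algorithm of Theorem 3.1. If it finds an assignment, return its set of values. If it reports that there is none, abandon the branch. If it finds a dense division, delete the value given by Lemma 4.3 from the domains of that class and restart. There are at most $kn$ restarts per branch.

By Lemma 4.1, every returned set is a solution. If the input has a solution, then one of the graphs from Theorem 2.2 has a shadowless solution, and hence a correct branch. In that branch the assignment of Lemma 4.2 survives all deletions, so a solution is returned.

There are $(k\log n)^{O(k)}$ graphs and branches. Each call to Theorem 3.1 takes time $(k+\Delta)^{O(k)}n^{O(1)}=(k\log n)^{O(k)}n^{O(1)}$. The claimed bound follows from (1). ∎

## 5 Irrelevant vertex rule: proof of Lemma 4.3

We first show that the candidates in an interval of a flow path lead to only a few vertices, and that different intervals do so through disjoint parts of $G$. This takes the place of the soybeans of [9].

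**Lemma 5.1.** *Let a set of candidates for $P\in\mathcal P_i$ be partitioned into consecutive intervals $I_1,\dots,I_\alpha$. In polynomial time one can find pairwise disjoint sets $W_1,\dots,W_\alpha$ of non-terminals and a map $w$ such that, for every $j$:*

- *each $u\in I_j$ belongs to $W_j$ and reaches $w(u)$ in $G[W_j]$; and*
- *$w$ takes at most $k$ values on $I_j$.*

*The same holds with "reaches $w(u)$" replaced by "is reached from $w(u)$".*

*Proof.* By (F1), the sets $Y_i(u)$ grow as $u$ moves along $P$. Put $C_0=\emptyset$ and $C_j=Y_i(\max I_j)$, and define
$$W_j=\{x \text{ a non-terminal}: x^-\in C_j\setminus C_{j-1}\}.$$
These sets are pairwise disjoint. For $j\ge1$, the set $C_j$ is closed in $R_i$, contains $s_i$, and does not contain $t_i$. So $\delta^+(C_j)$ consists of at most $k$ unit arcs.

Let $u\in I_j$. Then $u^-\in C_j$. Also $u^-\notin C_{j-1}$. Otherwise (F1) would give $z^+\in Y_i(z)$ for $z=\max I_{j-1}$, contrary to (C1).

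Start at $u^-$, traverse $\bar u$, and continue along the path given by (C1). That path avoids $Y_i(u)\supseteq C_{j-1}$. Let $\bar x$ be the first arc of this walk that leaves $C_j$, and put $w(u)=x$. The walk from $u^-$ to $x^-$ stays in $C_j\setminus C_{j-1}$. It contains no terminal, since no path of $N$ passes through a terminal. It therefore gives a path from $u$ to $x$ in $G[W_j]$. There are at most $k$ possibilities for $x$.

For the second statement, reverse all arcs and use (C2). ∎

Now consider the division given in Lemma 4.3. By symmetry, assume $P\in\mathcal P_1$ and $Q\in\mathcal P_2$. Call the $\alpha$ intervals of $<_P$ *columns* and the $\beta$ intervals of $<_Q$ *rows*, and number both in increasing order. Select one vertex from every nonempty cell, and call the selected vertices *points*. Write $\mathrm{col}(b)$ and $\mathrm{row}(b)$ for the coordinates of a point $b$.

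Apply the first statement of Lemma 5.1 to the columns, obtaining sets $W_j$ and a map $w$. Apply the second to the rows, obtaining sets $W'_j$ and a map $w'$. For a point $b$, define two points, each possibly equal to $b$:

- $c(b)$ has the smallest row among the points in the column of $b$ with the same value of $w$ as $b$;
- $a(b)$ has the largest column among the points in the row of $b$ with the same value of $w'$ as $b$.

We say that $b$ *guards* a point $v$ if
$$\mathrm{col}(b)<\mathrm{col}(v)<\mathrm{col}(a(b))\quad\text{and}\quad \mathrm{row}(c(b))<\mathrm{row}(v)<\mathrm{row}(b).$$

The next lemma is where we use that there are only three terminal pairs.

**Lemma 5.2.** *Suppose that $v$ is guarded by $2k+1$ points with pairwise distinct columns and pairwise distinct rows. If the branch is correct, then $v\ne v_P$.*

*Proof.* Suppose $v=v_P=v_Q$. The solution $S$ meets at most $k$ sets $W_j$ and at most $k$ sets $W'_j$. Hence there is a guard $b$ such that $S$ avoids both $W_{\mathrm{col}(b)}$ and $W'_{\mathrm{row}(b)}$. For the rest of the proof, reachability refers to $G-S$.

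The point $c(b)$ precedes $v$ on both $P$ and $Q$. By Lemma 4.2, it reaches neither $t_1$ nor $t_2$. It does reach $w(b)$, so $w(b)$ reaches neither $t_1$ nor $t_2$. Since $S$ is shadowless, $w(b)$ reaches $t_3$. As $b$ reaches $w(b)$, it also reaches $t_3$.

Similarly, $a(b)$ follows $v$ on both paths, so it is reached from neither $s_1$ nor $s_2$. The same is then true of $w'(b)$, which reaches $a(b)$. Thus $s_3$ reaches $w'(b)$, and hence $b$. We have found an $s_3t_3$-path in $G-S$, a contradiction. ∎

**Lemma 5.3.** *If there are more than $\Delta(\alpha+\beta)$ points, then a point $v$ with guards as in Lemma 5.2 can be found in polynomial time.*

*Proof.* Put
$$h(b)=\mathrm{row}(b)-\mathrm{row}(c(b)),\qquad \ell(b)=\mathrm{col}(a(b))-\mathrm{col}(b).$$
At most $k$ points per column have $h(b)=0$, and at most $k$ per row have $\ell(b)=0$. Discard these points. Give each remaining point the *type* $(\lfloor\log h(b)\rfloor,\lfloor\log\ell(b)\rfloor)$. There are at most $(1+\log n)^2$ types. By the choice of $\Delta$, some type $(p,q)$ has more than $6k^2(\alpha+\beta)$ points. From now on we consider only points of this type, keeping the maps $a$ and $c$ as originally defined.

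Cut the array of cells into *tiles* of $2^p$ consecutive rows and $2^q$ consecutive columns. Let $\alpha_\theta$ and $\beta_\theta$ be the numbers of columns and rows occupied by points in the tile $\theta$.

Points in one column with the same value of $w$ have the same $c(b)$. Since $2^p\le h(b)<2^{p+1}$, they lie within $2^p$ consecutive rows, and so in at most two tiles. Thus each column is occupied in at most $2k$ tiles. The same argument applies to rows, and therefore
$$\sum_\theta(\alpha_\theta+\beta_\theta)\le2k(\alpha+\beta).$$
It follows that some tile $\theta$ contains more than $3k(\alpha_\theta+\beta_\theta)\ge(2k+1)(\alpha_\theta+\beta_\theta)$ points.

Number the occupied columns of $\theta$ consecutively, and do the same for its occupied rows. The sum of the two new coordinates takes fewer than $\alpha_\theta+\beta_\theta$ values, so some $2k+2$ points have the same sum. Listed by increasing column, these points have strictly increasing columns and strictly decreasing rows. Let $v$ be the last one. Each of the other $2k+1$ points $b$ satisfies
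$$0<\mathrm{col}(v)-\mathrm{col}(b)<2^q\le\ell(b),\qquad 0<\mathrm{row}(b)-\mathrm{row}(v)<2^p\le h(b).$$
So each of them guards $v$. All steps take polynomial time. ∎

Lemmas 5.2 and 5.3 together prove Lemma 4.3.

## 6 Shadow removal

Shadow removal was introduced by Marx and Razgon [15] and adapted to directed graphs in [4, 5]. The covering argument below is that of Chu et al. [6], who build on a lemma of Korhonen and Lokshtanov [13]. We include a proof of the two-sided directed version stated in Theorem 2.2.

Let $T$ be the set of sinks. Write $\partial C$ for the set of out-neighbours of $C$ outside $C$; the function $|\partial C|$ is submodular. A *region* of a non-terminal $v$ is a set $C\ni v$ of non-terminals such that $v$ reaches all of $C$ in $G[C]$ and $\partial C\cap T=\emptyset$. The set $\partial C$ is an *important separator* of $v$ if every region of $v$ that properly contains $C$ has a strictly larger boundary.

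We use the standard result that $v$ has at most $4^k$ important separators of size at most $k$, and that they can be listed in time $4^kn^{O(1)}$ [3, 5, 14].

**Lemma 6.1** ([6, 13]). *Let $Q$ be a path from a non-terminal $v$ to $T$. Some set of at most $k$ vertices of $Q-v$ meets every important separator of $v$ of size at most $k$.*

*Proof.* Start with $K=\{v\}$. Repeat the following while some region containing $K$ has boundary of size at most $k$. Among the regions containing $K$ with smallest boundary, choose an inclusion-wise maximal one, $C$. Mark a vertex $q$ of $Q$ in $\partial C$, and set $K=C\cup\{q\}$. The smallest boundary size is positive and strictly increases in each round. So at most $k$ vertices are marked.

Suppose an important separator $\partial C^*$ of size at most $k$ avoids all marked vertices. We claim that $K\subseteq C^*$ throughout, which contradicts the termination of the loop.

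Assume this holds at the start of a round. The vertices reached from $v$ in $G[C\cap C^*]$ form a region that contains $K$, and its boundary lies in $\partial(C\cap C^*)$. Hence $|\partial(C\cap C^*)|\ge|\partial C|$. By submodularity, $|\partial(C\cup C^*)|\le|\partial C^*|$. Since $C\cup C^*$ is a region, importance gives $C\subseteq C^*$. Finally, $q\in C^*\cup\partial C^*$, and $q$ is marked, so $q\in C^*$. ∎

A set $S$ of non-terminals is *closest to $T$* if no other set of at most $|S|$ non-terminals meets all paths from $S$ to $T$. Here a path may be met in its first vertex.

**Lemma 6.2.** *In time $(k\log n)^{O(k)}n^{O(1)}$ one can list $(k\log n)^{O(k)}$ sets of non-terminals with the following property. If $|S|\le k$ and $S$ is closest to $T$, then some listed set avoids $S$ and contains the reverse shadow of $S$.*

*Proof.* Number the vertices $1,\dots,n$. Try every prime $p=O((k^3\log n)^2)$ and every set of at most $k$ residues modulo $p$, and colour the vertices with these residues blue. For each colouring, list the set of non-terminals that have an entirely blue important separator of size at most $k$.

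Let $S$ be closest to $T$, and let $u$ be in its reverse shadow. The set $C$ reached from $u$ in $G-S$ is a region with $\partial C\subseteq S$. We claim that $\partial C$ is important. Otherwise, take a region $C'\supsetneq C$ with $|\partial C'|\le|\partial C|$. Since $\partial C\subseteq C'\cup\partial C'$, the set $(S\setminus\partial C)\cup\partial C'$ meets all paths from $S$ to $T$. It has size at most $|S|$, and it differs from $S$ because $C'$ contains a vertex of $\partial C$. This contradicts closestness.

Next, each $v\in S$ has a path to $T$ that avoids $S\setminus\{v\}$, again by closestness. Applying Lemma 6.1 to these paths gives a set $F$ of at most $k^2$ vertices. It is disjoint from $S$, and it meets every important separator of size at most $k$ of every vertex of $S$.

By Lemma 2.1, one of our colourings makes all of $S$ blue and no vertex of $F$ blue. The corresponding listed set contains the reverse shadow and avoids $S$. ∎

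*Proof of Theorem 2.2.* Apply Lemma 6.2 to $G$. For every listed set $B_1$, apply it again to the reversal of $G/B_1$, with the sources in the role of $T$. Output $B_1\cup B_2$ for every set $B_2$ so obtained.

For a solution $S$, let $\mathrm{Co}(S)$ be the set of non-terminals that reach a sink in $G-S$. Let $\mathrm{Mid}(S)$ be the set of those members of $\mathrm{Co}(S)$ that are also reached from a source in $G-S$. Choose a solution $S$ that minimizes $(|S|,|\mathrm{Mid}(S)|,|\mathrm{Co}(S)|)$ lexicographically.

We first show that $S$ is closest to $T$. Suppose that $S'\ne S$, with $|S'|\le|S|$, meets all paths from $S$ to $T$. Every walk to $T$ that avoids $S'$ also avoids $S$. Thus $S'$ is a minimum solution, $\mathrm{Mid}(S')\subseteq\mathrm{Mid}(S)$, and $\mathrm{Co}(S')\subseteq\mathrm{Co}(S)$. Take $x\in S'\setminus S$. By minimality of $S'$, there is a path from $x$ to $T$ that avoids $S'\setminus\{x\}$. Its part after $x$ avoids $S'$, and hence avoids $S$. So $x\in\mathrm{Co}(S)\setminus\mathrm{Co}(S')$, contrary to the choice of $S$.

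Hence some $B_1$ avoids $S$ and contains its reverse shadow. We next show that $S$ is closest to the sources in the reversal of $G/B_1$. Suppose that $S'\ne S$, with $|S'|\le|S|$, meets all paths from the sources to $S$ in $G/B_1$. Then it also meets all such paths in $G$. By the mirror image of the previous argument, $S'$ is a minimum solution, $\mathrm{Mid}(S')\subseteq\mathrm{Mid}(S)$, and any $x\in S'\setminus S$ is reached from a source in $G-S$. Since $x\notin B_1$, it also reaches a sink in $G-S$. So $x\in\mathrm{Mid}(S)\setminus\mathrm{Mid}(S')$, again a contradiction.

Hence some $B_2$ avoids $S$ and contains its forward shadow in $G/B_1$. Bypassing preserves reachability, so $S$ is a shadowless solution of $G/(B_1\cup B_2)$. ∎

## 7 Faster flow-augmentation

This section proves Theorem 2.3. It is independent of Sections 3–6.

### 7.1 Records

A *list* is a sequence of distinct vertices. We also regard a path as a list.

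Given lists $L,M$ and a directed graph $R$, scan $L$ from the beginning. Whenever the current vertex $x$ reaches, in $R$, an entry of $M$ later than every entry reached by earlier vertices of $L$, record the pair $(x,y)$, where $y$ is the last entry of $M$ that $x$ reaches. The resulting pairs $(x_1,y_1),\dots,(x_r,y_r)$ are the *records* of $(L,M)$. The $x_j$ appear in this order in $L$, and the $y_j$ appear in this order in $M$.

**Lemma 7.1.**

1. *If a prefix of $L$ reaches some entry of $M$, then the last entry it reaches is $y_j$ for some $j$ with $x_j$ in that prefix.*
2. *If $\pi_j$ is any path from $x_j$ to $y_j$ in $R$, then $\pi_1,\dots,\pi_r$ are pairwise vertex-disjoint.*

*Proof.* The first statement follows from the definition. If $\pi_i$ met $\pi_j$ for $i<j$, then $x_i$ would reach $y_j$, contrary to the choice of $y_i$. ∎

### 7.2 The algorithm

The state of the algorithm consists of:

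- an arc set $A$;
- a maximum flow $\mathcal P$ of $H=N+A$, with residual graph $R$;
- a family of *lower lists* and a family of *upper lists*.

Initially $A=\emptyset$, the only lower list is $(s)$, and the only upper list is $(t)$. The algorithm fails whenever the maximum flow value exceeds $k$. Records are always taken in the current graph $R$.

For a lower list $L$ and a path $P\in\mathcal P$, the records of $(L,P)$ define arc-disjoint *pieces*
$$I_j=P[y_j,y_{j+1}]\quad(1\le j\le r),\qquad\text{where } y_{r+1}=t.$$
For $J\subseteq\{1,\dots,r\}$, let $P^J$ list the vertices of the pieces $I_j$ with $j\in J$, in their order on $P$.

The algorithm makes at most $3k$ *moves*, each of one of the following kinds.

- **Augment.** Choose a lower list $L$ and an upper list $M$ such that $(L,M)$ has at least one record. Add to $A$ the arcs
$$sx_1,\quad y_1x_2,\quad\dots,\quad y_{r-1}x_r,\quad y_rt,$$
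omitting loops, and recompute a maximum flow.
- **Add a lower list.** Choose $L$, $P$, and $J$ as above, and add $P^J$ to the lower lists.
- **Add an upper list.** This is the mirror image of the previous move. Reverse all arcs and lists, and exchange $s$ with $t$ and lower lists with upper lists.

An augmenting move increases the flow value, since the new arcs and the paths $\pi_j$ form a residual walk from $s$ to $t$.

After its moves, the algorithm performs a final step.

- **Finish.** For every $P\in\mathcal P$, choose a lower list $L$ and a set $J$. Replace $P$ by the path that starts at $s$, traverses the pieces $I_j$ with $j\in J$ in order, and ends at $t$. Each gap is bridged by a new arc, which is added to $A$. Return $A$ and the new flow if that flow is maximum, and fail otherwise.

We specify how the choices are made in Section 7.4.

### 7.3 Making progress

Fix a star cut $Z=\delta^+(X)$ with source side $X$ and $|Z|\le k$. Call a state *safe* if no arc of $A$ leaves $X$. In a safe state, $Z$ is still the set of arcs leaving $X$ in $H$. Hence $|\mathcal P|\le k$, and by (F2) at most $k$ arcs of $R$ leave $X$.

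The following objects are used only in the analysis. Let $U$ be the union, over all lower lists, of the longest prefix contained in $X$. Let $U'$ be the union, over all upper lists, of the longest suffix disjoint from $X$. Thus $s\in U$ and $t\in U'$. Let $Y$ be the set of vertices reached from $U$ in $R$, and let $Y'$ be the set of vertices that reach $U'$ in $R$. Define the potential
$$\Phi=|\mathcal P|+|\{uv\in Z:u\in U\}|+|\{uv\in Z:v\in U'\}|.$$
In a safe state, $0\le\Phi\le3k$. No move decreases any of the three terms.

**Lemma 7.2.** *Consider a safe state and a path $P\in\mathcal P$. Let $y$ be the last vertex of $P$ in $Y$, and suppose $y\in X$. Let $e$ be the first arc of $Z$ on $P[y,t]$, and let $d$ be its tail.*

*Then there are a lower list $L$, an index $j^*$, and a set $F$ of at most $2k$ other indices such that $e$ lies in the piece $I_{j^*}$ and the following holds. Whenever $j^*\in J$ and $J\cap F=\emptyset$, all vertices of $P^J$ up to and including $d$ belong to $X$.*

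*Proof.* Choose a lower list $L$ whose longest prefix in $X$ reaches $y$. Then $y$ is the last vertex of $P$ reached by that prefix. By Lemma 7.1, $y=y_h$ for some record of $(L,P)$ with $x_1,\dots,x_h\in X$. The arc $e$ lies in a piece $I_{j^*}$ with $j^*\ge h$, and all vertices of $P[y,d]$ belong to $X$.

Let $F$ consist of the indices $j<h$ for which $I_j$ has a vertex outside $X$. For such an index we have $x_j\in X$. So either $\pi_j$ contains a residual arc leaving $X$, or $I_j$ contains an arc of $Z$. The paths $\pi_j$ are vertex-disjoint and the pieces are arc-disjoint, so each alternative occurs for at most $k$ indices. Hence $|F|\le2k$.

If $J$ avoids $F$, then every vertex of $P^J$ up to $d$ lies either in a piece contained in $X$ or on $P[y,d]$. ∎

This proof uses only that $s\in X$, $t\notin X$, and $\delta^+(X)$ consists of at most $k$ unit arcs. Its mirror image, with $X$ replaced by its complement, therefore holds for upper lists.

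Call a choice of $J$ *good* if it contains $j^*$ and avoids $F$, for the data supplied by Lemma 7.2 or its mirror image.

**Lemma 7.3.** *In a safe state, either some move preserves safety and increases $\Phi$, or the finishing step can return a pair compatible with $Z$. In both cases, once the lists and paths are suitably chosen, any good choices of the sets $J$ work.*

*Proof.* We distinguish three cases.

**Case 1: $Y\cap Y'\ne\emptyset$.** Then a vertex of $U$ reaches a vertex of $U'$ in $R$. Choose corresponding lists $L$ and $M$. By Lemma 7.1, there is a record $(x_h,y_h)$ with
$$x_1,\dots,x_h\in X\qquad\text{and}\qquad y_h,\dots,y_r\notin X.$$
Every arc added by the augmenting move has its head among $x_1,\dots,x_h$ or its tail among $y_h,\dots,y_r$. So none of them leaves $X$. The move preserves safety and increases $|\mathcal P|$.

From now on, assume $Y\cap Y'=\emptyset$. Then $Y$ and the complement of $Y'$ are both closed, contain $s$, and do not contain $t$. By (F1), $\delta^+(Y)$ consists of one unit arc $e_P$ on each path $P\in\mathcal P$. The tail $y_P$ of $e_P$ is the last vertex of $P$ in $Y$.

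**Case 2: some arc of $H-Z$ leaves $Y$ and has its tail in $X$, or some arc of $H-Z$ enters $Y'$ and has its head outside $X$.** The two alternatives are mirror images, so consider the first. The arc is $e_P$ for some $P$. Apply Lemma 7.2 to $P$. Since $e_P\notin Z$, the vertex $d$ comes strictly after $y_P$. Hence $d\notin Y$, and in particular $d\notin U$. Adding the lower list $P^J$, for any good $J$, puts $d$ into $U$. As $d$ is the tail of an arc of $Z$, the potential increases. The set $A$ does not change.

**Case 3: neither of the above cases applies.** Each vertex of $X$ is reached from $s$ by a path inside $X$. Such a path uses no arc of $Z$, so it cannot leave $Y$. Hence $X\subseteq Y$.

Let $K$ be the set of vertices that reach $t$ in $H-X$. A path in $H-X$ uses no arc of $Z$, so it cannot enter $Y'$ from outside. Hence $K\subseteq Y'$.

The arcs from $X$ to $K$ belong to $Z$. They form a cut of $H$, since every $st$-path uses one of them immediately after its last vertex in $X$. They also belong to $\delta^+(Y)$, because $X\subseteq Y$ and $K\cap Y=\emptyset$. This cut meets every $P\in\mathcal P$, so it contains every $e_P$. In particular, $e_P\in Z$ and $y_P\in X$ for all $P$.

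Apply Lemma 7.2 to every $P$; now $e=e_P$ and $d=y_P$. Finish with good sets $J$. The path replacing $P$ contains $e_P$. Its vertices before this arc lie in $X$, and its vertices after this arc lie outside $Y\supseteq X$. So $e_P$ is its only arc in $Z$.

Each newly added arc has both ends in $X$ or both ends outside $Y$. It therefore leaves neither $X$ nor $Y$. Thus no arc of $A$ leaves $X$, and $\delta^+(Y)=\{e_P:P\in\mathcal P\}$ remains a cut. The new paths use only unit arcs of the paths they replace, so they form a flow. This flow is maximum, since its value equals the size of that cut. The returned pair is compatible with $Z$. ∎

### 7.4 Making the choices

*Proof of Theorem 2.3.* The initial state is safe. By Lemma 7.3 and the bound $\Phi\le3k$, some sequence of at most $3k$ moves, followed by the finishing step, returns a pair compatible with $Z$.

There are always at most $3k+2$ lists and at most $k$ flow paths. So, apart from the sets $J$, each move has $O(k^2)$ options. The finishing step chooses one list for each of at most $k$ paths. In total, at most $4k$ sets $J$ are chosen.

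For the randomized algorithm, choose the kind of each step, the lists, and the paths uniformly at random, and fail if the chosen step is unavailable. Form each set $J$ by including every index independently with probability $1/(2k+1)$. It is good with probability at least
$$\frac1{2k+1}\left(1-\frac1{2k+1}\right)^{2k}\ge\frac1{3(2k+1)}.$$
The algorithm makes $O(k)$ choices, and each is suitable with probability $k^{-O(1)}$ given the earlier ones. The success probability is therefore $2^{-O(k\log k)}$, and the running time is polynomial.

For the deterministic algorithm, try all kinds of steps, all lists, and all paths. For $J$, try every residue class modulo every prime $p=O((k\log n)^2)$. There are at most $n$ pieces, so Lemma 2.1 applies to the differences $j-j^*$ with $j\in F$. For one of these primes, the residue class of $j^*$ is good. The search tree has depth $O(k)$ and branching $(k\log n)^{O(1)}$, which gives the claimed bounds. ∎
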